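\documentclass{article}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{url}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mb}{\bar m}
\newcommand{\avg}[1]{\langle #1 \rangle}
\newcommand{\EC}{\textsc{Exact Cover}}
\newcommand{\POS}{\textsc{Positive 1-in-$k$ SAT}}
\newcommand{\dstar}{d^\star_k}

\begin{document}

\title{The phase transition in random exact cover with independent clauses}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An instance of \EC, or \POS, has $n$ Boolean variables and $m$ clauses, each of which lists $k$ variables and requires exactly one of them to be true. We choose the clauses independently, so that the degrees of the variables are Poisson with mean $d=km/n$. For all sufficiently large $k$ we prove that there is a sharp satisfiability threshold $\dstar$, and that it is exactly the value predicted by survey propagation. It satisfies
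\[
\dstar=\frac{\e}{\e-1}\,\ln k+O(1/\ln k)\,.
\]
We use the first and second moments only to show that two random clusters of solutions have a small overlap. We then count the clusters with the cavity method, allowing a few clauses to go uncovered, and finally show that these clauses can be covered too.
\end{abstract}

\section{Introduction}

A \POS\ formula consists of $n$ variables and $m$ clauses, each clause being a set of $k$ variables. A solution, or exact cover, is a set $T$ of variables that meets every clause exactly once. Let $F_{n,d,k}$ be the formula with $m=\lfloor dn/k\rfloor$ independent, uniformly random clauses, where $d$ and $k$ are constants.

For this problem, the survey propagation equations of statistical physics~\cite{mpz,rsz,locked} take the following form. We look for a random pair $(b,c)$ with $0\le c\le\min(1,b)$. Given $r$ independent copies of it, put
\[
Q^{(r)}=1-\prod_{i=1}^r(1-c_i)\,,\qquad S^{(r)}=Q^{(r)}+\sum_{i=1}^r(b_i-c_i)\,.
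\]
If $D$ is Poisson with mean $d$ and the $(Q_j,S_j)$ are independent copies of $(Q^{(k-1)},S^{(k-1)})$, we require
\begin{equation}\label{eq:sp}
(b,c)\;\overset{\text{law}}{=}\;\Big(\prod_{j=1}^D\frac1{S_j}\,,\ \prod_{j=1}^D\frac{Q_j}{S_j}\Big)\,.
\end{equation}
The predicted number of clusters of solutions is $\e^{n\Sigma(d)+o(n)}$, where
\begin{equation}\label{eq:sigma}
\Sigma(d)=\E\ln(1+b-c)+d\,\E\ln S^{(k-1)}-d\,\frac{k-1}{k}\,\E\ln S^{(k)}\,.
\end{equation}
We call a solution of~\eqref{eq:sp} \emph{tame} if it obeys the moment and tail bounds listed in Section~\ref{sec:cavity}. Our result is that the formula becomes unsatisfiable exactly where $\Sigma$ reaches zero.

\begin{theorem}\label{thm:main}
There is a constant $k_0$ such that the following holds for all $k\ge k_0$. For each $d$ between $d_-=1.5\ln k$ and $d_+=1.6\ln k$, equation~\eqref{eq:sp} has a unique tame solution. The resulting function $\Sigma$ is continuous, and $\Sigma(d_-)>0>\Sigma(d_+)$. If $\dstar$ is its smallest root, then for any $d>0$,
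\[
\lim_{n\to\infty}\Pr[\text{$F_{n,d,k}$ is satisfiable}]=\begin{cases}1&d<\dstar\\0&d>\dstar\,.\end{cases}
\]
Moreover $\dstar=\frac{\e}{\e-1}\ln k+O(1/\ln k)$.
\end{theorem}
\noindent
We have not tried to optimize $k_0$, and small values such as $k=3$ remain open.

When every variable has degree exactly $d$, the threshold is about $\ln k+1$ and is given by the first moment. This was shown by Cooper, Frieze, Molloy and Reed~\cite{cfmr} in the language of hypergraph matchings, and by Moore~\cite{moore}. Panagiotou and Pasch~\cite{pp} did the same for regular 2-in-$k$ formulas. These problems are locked in the sense of Zdeborov\'a and M\'ezard~\cite{locked}, so their solutions are isolated. With independent clauses, the degrees fluctuate and variables of degree one create local moves. The solutions then form clusters, and it is the clusters that we have to count.

Earlier work on independent clauses concerns $k=3$. Kalapala and Moore~\cite{km} proved satisfiability for $m/n<0.546$, Knysh, Smelyanskiy and Morris~\cite{ksm} obtained the upper bound $0.644$, and Raymond, Sportiello and Zdeborov\'a~\cite{rsz} predicted the value $0.626$ using survey propagation. To our knowledge, not even the existence of a limiting threshold was known for any $k\ge3$. If literals are negated at random the problem is quite different, and its threshold is known~\cite{acim}.

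Theorem~\ref{thm:main} is the analogue for \EC\ of the theorem of Ding, Sly and Sun~\cite{dss} for $k$-SAT with large $k$. Recently a limiting threshold has been shown to exist for $k$-SAT~\cite{carenini,openai1} and NAE-$k$-SAT~\cite{zakharov} for every $k\ge 3$, and Panchenko~\cite{panchenko-sat} has given a variational formula for the former. The upper bound in~\cite{dss} comes from interpolation, which needs a convexity property that we do not have here. The lower bound comes from a second moment conditioned on large neighborhoods. We use neither.

Instead we follow a strategy that Talagrand~\cite{talagrand} used for the $p$-spin model: a crude moment calculation confines the overlap, and the cavity method does the rest. We apply it to clusters, using Panchenko's description of the cavity method by exchangeable arrays~\cite{panchenko-spin} and the scheme of Aizenman, Sims and Starr~\cite{ass}. The main difficulty is that a new clause can shift all the weight onto very rare clusters. We control this in Lemma~\ref{lem:tails} with an argument modeled on sample compression in learning theory~\cite{lw}. The last step passes from $o(n)$ uncovered clauses to none. Deletion arguments with this purpose are used for $k$-SAT in~\cite{openai2,panchenko-sat}, and the idea of trading a short constraint for many longer ones goes back to Friedgut~\cite{friedgut}.

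We write w.h.p.\ for ``with probability $1-o(1)$ as $n\to\infty$.'' Throughout, $k$ is large, $d\in[d_-,d_+]$, $\mb=dn/k$ and $\tau=\e^{-\sqrt d}$. The letter $C$ and the notation $O(\cdot)$ involve absolute constants unless we say otherwise. A quantity is \emph{negligible}, written $\iota$, if it is $O(d^{-j})$ for each fixed $j$. Thus every positive power of $\tau$ is negligible, and $\e^{-\Omega(d)}$ is smaller than every such power.

\section{Clusters}\label{sec:clusters}

We start by enlarging the model. A clause is now a list of slots, each filled with an independent uniform variable. Given $\eta\in[0,1]$, let $K=k-1$ with probability $\eta$ and $K=k$ otherwise. In the formula $F_n(d,\eta)$, the number of clauses with $r$ slots is Poisson with mean $\Pr[K=r]\,dn/r$. The total number of clauses is then $m=(1+O(1/k))\mb$ w.h.p. The short clauses are needed only for Section~\ref{sec:boost}. Satisfiability is monotone, and the probability that no clause repeats a variable is bounded away from zero. So it is enough to prove Theorem~\ref{thm:main} for $F_n(d,0)$.

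For a set $T$ of variables, $\deg T$ is the number of slots it occupies. We call $T$ a \emph{packing} if it occupies at most one slot of each clause. It then leaves $u(T)=m-\deg T$ clauses uncovered. We call a set \emph{closed} if no clause has exactly one slot in it, and \emph{connected} if it is connected by shared clauses. If two packings cover the same clauses, then each component of their symmetric difference is closed.

\begin{lemma}\label{lem:nice}
There is an absolute constant $\eps_0\in(0,1/2)$ such that, with probability $1-n^{-\omega(1)}$, the formula is \emph{nice}: no closed set has degree in $[\tau^5\mb,\eps_0\mb]$, and no connected closed set has degree in $(\ln^2n,\eps_0\mb]$.
\end{lemma}

\begin{proof}
We may ignore variables of degree zero, and assume that $m\le2\mb$ and that there are $(d+o(1))n$ slots. Consider closed sets of $j$ variables that occupy $\ell\le\eps_0\mb$ slots in $h$ clauses, so that $j\le\ell$ and $h\le\ell/2$. Put $y=dj/\ell$. Since $k\e^{-d}\le\e^{-d/3}$, the expected number of such sets is at most
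\[
\frac{m^h}{h!}\,\frac{(kh)^\ell}{\ell!}\,\frac{n^j}{j!}\Big(\frac jn\Big)^{\!\ell}\e^{-j(d-1)}
\le C^\ell\Big(\frac{\ell}{\mb}\Big)^{\!\ell-j-h}y^{\ell-j}\,\e^{-y\ell/3}\,.
\]
If $j\le\ell/4$, this is at most $(2C\eps_0^{1/4})^\ell$, which is at most $\e^{-\ell}$ for small $\eps_0$. If $j>\ell/4$, then $y^{\ell-j}\e^{-y\ell/3}\le(d\e^{-d/12})^\ell$. The factor $(\ell/\mb)^{\ell-j-h}$ is at most $\tau^{-5\ell/2}$ if $\ell\ge\tau^5\mb$. It is at most $\mb$ for connected sets, since they have $j+h\le\ell+1$. In every case we get at most $\mb\e^{-\ell}$, and we sum over $j$, $h$ and $\ell>\ln^2n$.
\end{proof}

Two packings are \emph{close} if they cover the same clauses and their symmetric difference has degree at most $\eps_0\mb$. The \emph{clusters} are the classes of the equivalence relation this generates. For $z\in(0,4]$ we give each cluster the weight $z^u$, where $u$ is the number of clauses it leaves uncovered. Let $Z$ be the total weight. A \emph{random cluster} is one chosen with probability proportional to its weight. The \emph{spin} of a variable in a cluster is $1$ if it belongs to every member, $0$ if it belongs to none, and $*$ otherwise.

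In a nice formula, close packings differ by degree less than $\tau^5\mb$, so closeness is already transitive. Call the maximal connected closed sets of degree at most $\ln^2n$ \emph{blocks}; an isolated variable is a block by itself. Unions of closed sets are closed. So by niceness, distinct blocks share no variable and no clause. Adding them one at a time shows that their total degree is less than $\tau^5\mb$. A cluster is therefore a Cartesian product: its members agree outside the blocks, and each block independently chooses how to cover a prescribed set of clauses.

\begin{lemma}\label{lem:add}
Let $F^+$ be obtained from $F$ by adding $D\le\sqrt n$ clauses, and possibly one new variable that occurs only in them. Suppose both formulas are nice. Then the clusters of $F^+$ correspond to the pairs $(\mathcal C,U)$, where $\mathcal C$ is a cluster of $F$, $U$ is a set of new clauses, and some member of $\mathcal C$ extends to a packing whose uncovered new clauses are exactly $U$. If $V$ is the set of old variables in the new clauses, then
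\begin{equation}\label{eq:lip}
z^D\prod_{v\in V}\big(1+z^{-\deg v}\big)^{-1}\le\frac{Z(F^+)}{Z(F)}\le(1+z)^D\,.
\end{equation}
\end{lemma}

\begin{proof}
Restricting to $F$ changes the degree of a symmetric difference by at most $kD$, which is less than the gap in Lemma~\ref{lem:nice}. This gives the correspondence and the upper bound. For the lower bound, pick one member $T$ of each cluster of $F$. The cluster of $T\setminus V$ and the set $T\cap V$ together determine the cluster of $T$. Hence the clusters with a member disjoint from $V$ carry at least a fraction $\prod_{v\in V}(1+z^{-\deg v})^{-1}$ of $Z(F)$. Each of them extends with all the new clauses uncovered.
\end{proof}

For fixed $k$ and $z$ we always have $|\ln Z|=O(n+m)$, so formulas that are not nice contribute nothing in the limit. By~\eqref{eq:lip}, adding a random clause, or a variable together with its random clauses, changes $\ln Z$ by an amount with bounded second moment. The Poincar\'e inequality for Poisson processes bounds $\mathrm{Var}\ln Z$ by the expected number of clauses times this second moment, so $\ln Z=\E\ln Z+o(n)$ w.h.p. It also follows that the functions $n^{-1}\E\ln Z$ are equicontinuous in $(d,z,\eta)$ for $z>0$, since in addition $|\partial\ln Z/\partial\ln z|\le m$.

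\section{The first and second moments}\label{sec:moments}

In this section we show that if $Z$ is not far below its first moment bound, then random clusters have small overlaps. For $z\in[0,4]$, define $x$, $s$ and $\Phi$ by
\[
s=k\e^{-d(1-x)}\,,\qquad x(z+s)=1\,,\qquad\Phi=\frac sd-\ln x-sx\,.
\]
Put $x_0=1-(\ln k)/d\in[1/3,3/8]$, so that $s=\e^{d(x-x_0)}$. The solution is unique, with $1/5\le x\le x_0+O(1/d)$ and $s\le5$. In particular $z+s\ge2.6$, and
\begin{equation}\label{eq:small}
k\e^{-d(1-x^2-\iota)}\le\e^{-0.21d}\,.
\end{equation}
Let $\eps=\eps_0/20$ and $\phi=\liminf_n\E\ln Z/\mb$. We say that $(d,z,\eta)$ with $z>0$ is \emph{good} if $\phi>\Phi-\tau^{10}$ and one of the following holds: either $d=d_-$, or $z<\eps$ and $\phi>2z$.

\begin{lemma}\label{lem:overlap}
At a good point, two independent random clusters have the following properties w.h.p. In each of them, the number of spins $1$ is within $\tau n/k$ of $sn/k$, and the number of spins $*$ is at most $\tau^4n/k$. At most $\tau^4n/k$ variables have spin $1$ in both.
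\end{lemma}

\begin{proof}
A spin $*$ lies in a block. There are at most $\tau^5\mb+2\e^{-d}n\le\tau^4n/k$ such variables w.h.p. For the other claims we represent each cluster by one of its members, and bound sums over all packings.

Condition on the clause sizes and the degrees, which w.h.p.\ satisfy $\sum_vy^{\deg v}=n(\e^{-d(1-y)}+o(1))$ for each fixed $y\in(0,1)$. The copies of the variables are now matched uniformly to the slots. Placing the copies of $T$ one at a time, the probability that $T$ is a packing is at most $\e^{O(m/k)}\Pi(\deg T)$, where $\Pi(j)=\prod_{i<j}(1-i/m)$. With $u=m-\deg T$ we have
\[
z^u\,\Pi(\deg T)=\frac{m!}{m^m}\,\frac{(zxm)^u}{u!}\,x^{-u}\le\e^{m(-sx-\ln x+o(1))}\,x^{\deg T}\,.
\]
Also $\sum_T\lambda^{|T|}x^{\deg T}\le\exp(\lambda\sum_vx^{\deg v})=\exp(\lambda sn/k+o(n))$. Taking $\lambda=1$ gives $\phi\le\Phi+O(1/k)$. Taking $\lambda=\e^{\pm\tau/20}$ shows that the packings with $||T|-sn/k|>\tau n/2k$ have expected total weight at most $\exp\mb(\Phi-\Omega(\tau^2/d))$. This is exponentially smaller than $Z$, which proves the claim about spins $1$.

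Next consider pairs with $\deg(T\cap T')=qm$. Placing $T\cap T'$ first, the probability that both are packings is at most $\e^{O(m/k)}\Pi(\deg T)\Pi(\deg T')/\Pi(qm)$. Here $\Pi(qm)\ge\exp(m\int_0^q\ln(1-t)\,\mathrm dt)\ge\e^{-q^2m}$. With $y=x_0\e^{-\eps}$, the sum over these pairs obeys
\[
\sum x^{\deg T+\deg T'}\le\Big(\frac{x^2}{y}\Big)^{\!qm}\prod_v\big(1+2x^{\deg v}+y^{\deg v}\big)
\le\Big(\frac{x^2}{y}\Big)^{\!qm}\exp\mb\big(2s/d+\e^{-\Omega(d)}\big)\,.
\]
So their expected total weight is at most
\[
\exp m\big(2\Phi+q\,(q+\ln x_0+2\eps)+\e^{-\Omega(d)}\big)\,.
\]
If $d=d_-$ then $\ln x_0=-\ln3$, and $q+\ln x_0+2\eps\le-\eps$ for all $q\le1$. Thus the pairs with $q\ge\tau^5$ carry a vanishing fraction of $Z^2$.

Otherwise $z<\eps$, so $s>1$ and $x>x_0$. Since $\Phi\ge\phi-O(1/k)\ge-O(1/k)$, we get $\ln x_0\le-1+\eps$. The same argument then excludes $\tau^5\le q\le1-4\eps$. Finally, fix $T$. Any two packings that have $q>1-4\eps$ with $T$ differ from each other by degree at most $16\eps m$. If they cover the same clauses, they lie in the same cluster. All such clusters together therefore weigh at most $(1+z)^m$, which is $o(Z)$ because $\phi>2z$.

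A variable with spin $1$ has positive degree, so w.h.p.\ at most $\tau^5m\le\tau^4n/k$ variables have spin $1$ in both clusters.
\end{proof}

\section{The cavity method}\label{sec:cavity}

A \emph{survey} is a probability vector $p=(p_0,p_1,p_*)$. We describe it by
\[
a=p_0+p_*\,,\qquad b=\frac{p_1+p_*}{a}\,,\qquad c=\frac{p_*}{a}\,,\qquad f=b-c=\frac{p_1}{a}\,.
\]
Note that $1/a=1+f$. For a law on surveys, we will use the following conditions:
\begin{align*}
\mathrm{(A)}&\qquad|k\,\E p_1-s|\le\tau\,,\qquad k\,\E p_1^2\le\tau^4\,,\qquad k\,\E p_*\le\tau^4\,;\\
\mathrm{U}(y_1)&\qquad\Pr[b>\e^y]\le\e^{-d^2-100y}\quad\text{for }0\le y\le y_1\,;\\
\mathrm{L}(y_1)&\qquad\Pr[b<\e^{-2y}]\le\e^{-y}\quad\text{for }d^2\le y\le y_1\,.
\end{align*}
The law is \emph{tame} if it satisfies (A), and $\mathrm U(y_1)$ and $\mathrm L(y_1)$ for all $y_1$. In Theorem~\ref{thm:main} this is meant with $z=0$.

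A \emph{state} is a measurable map $P$ from $[0,1]$ to surveys, regarded as an element of $L^2$. Its \emph{profile} is the law of $P(v)$ for uniform $v$, and we say that a state satisfies a condition if its profile does. A pair of states likewise has a joint profile.

A \emph{gadget} is a new variable with $D$ clauses, where $D$ is Poisson with mean $d$. Each clause independently has $K-1$ other slots. We call these slots \emph{inputs}, and mark each with an independent uniform point of $[0,1]$. A state then assigns a survey to each input. For a clause with input surveys $p_i$, put
\[
Q=1-\prod_i(1-c_i)\,,\qquad S=z+Q+\sum_if_i\,,\qquad X=\frac1S\,,\qquad Y=\frac QS\,,\qquad t=S\prod_ia_i\,.
\]
Note that $S\ge\max_ib_i$, and that deleting inputs can only decrease $S$.

To see what these quantities mean, take a cluster in which no two inputs lie in the same block. Let $\mathbf A_j$ indicate that the inputs of clause $j$ can have exactly one true variable, and let $\mathbf B_j$ indicate that they can all be false. By Lemma~\ref{lem:add}, the extensions in which the new variable has spin $0$, $1$ and $*$ have relative weights
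\begin{equation}\label{eq:weights}
\prod_j(z\mathbf B_j+\mathbf A_j)-\prod_j\mathbf A_j\mathbf B_j\,,\qquad\prod_j\mathbf B_j-\prod_j\mathbf A_j\mathbf B_j\,,\qquad\prod_j\mathbf A_j\mathbf B_j\,.
\end{equation}
Now draw the input spins independently from their surveys, and write the expectations of~\eqref{eq:weights} as $W\hat p$, where $\hat p$ is a survey. For each clause we have $\E\mathbf B=\prod_ia_i$, $\E\mathbf{AB}=Q\prod_ia_i$ and $\E(z\mathbf B+\mathbf A)=t\le5$. Hence, if all the $a_i$ are positive,
\begin{equation}\label{eq:new}
\hat b=\prod_jX_j\,,\qquad\hat c=\prod_jY_j\,,\qquad W=(1+\hat f)\prod_jt_j\,.
\end{equation}
If $B$ is the product of the $a_i$ over all inputs of the gadget, then $\prod_jt_j=B/\hat b$ and $B\le W\le5^D$. The \emph{survey map} sends a profile to the law of $\hat p$. For $z=\eta=0$, its fixed points are the solutions of~\eqref{eq:sp}.

Fix a good point. Let $F^+=F_{n+1}(d,\eta)$, with variables $0,\ldots,n$, and let $F$ consist of the clauses that avoid variable $0$. The total variation distance between $F$ and $F_n(d,\eta)$ is $o(1)$, and the proof of Lemma~\ref{lem:nice} applies to $F$ as well. Take independent random clusters $\ell=1,2,\ldots$ of $F$, and let $\sigma^\ell_i$ be the spin of variable $i$ in cluster $\ell$. Pass to a subsequence along which this array converges in law.

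The limit is exchangeable in $\ell$ and in $i$, so we can apply the Aldous--Hoover theorem~\cite{aldous}. It gives a random probability measure $G$ on states such that the array is generated as follows. Draw states $P_\ell$ independently from $G$, draw independent uniform points $v_i$, and then draw each $\sigma_i^\ell$ independently from $P_\ell(v_i)$. We write $\avg\cdot$ for an average over states, and use a prime for a second state.

By Lemma~\ref{lem:overlap}, almost every state satisfies (A). For the middle condition, the lemma gives $k\int p_1p_1'\le\tau^4$ for two independent states, and almost every state is a limit of states drawn independently of it.

\begin{lemma}\label{lem:inv}
Let the gadget be independent of $G$.
\begin{enumerate}
\item Let $P,P'$ be drawn from $G$, let $\pi$ be their joint profile, and put $w=WW'/\avg W^2$. For any measurable $H\ge0$, almost surely
\begin{equation}\label{eq:inv}
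\E[w\mid\pi]\int H\,\mathrm d\pi=\E[wH(\hat p,\hat p')\mid\pi]\,.
\end{equation}
\item Almost every state has $0<b<\infty$ almost everywhere.
\item Let $\mathcal S$ be a set containing almost every state, and let $\mathcal E$ be a set of surveys. Suppose $\E\big[\avg{W\one\{\hat p\in\mathcal E\}}/\avg W\big]\le\delta$ whenever $\avg\cdot$ is the average for a probability measure on $\mathcal S$. Then almost every profile gives $\mathcal E$ probability at most $\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Any fixed number of random variables lie w.h.p.\ in no common block. So the gadget of variable $0$ reweights the clusters of $F$ as in~\eqref{eq:weights}, and does not change the spins of other random variables. By~\eqref{eq:lip}, the normalizing factor $Z(F^+)/Z(F)$ is tight in $(0,\infty)$. Approximating its negative powers by polynomials, we can express probabilities for the array of $F^+$ in terms of finitely many entries of the array of $F$. Thus the array of $F^+$ converges too. In its limit, the states are drawn from the measure $G^+$ with density $W/\avg W$ with respect to $G$, and column $0$ is drawn from $\hat p$. The columns $0,1,2,\ldots$ of this array are exchangeable.

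We claim that the surveys can be recovered from the spins by a rule that treats all columns alike. The fraction of columns in which two rows agree is the inner product of their states. Condition on the states of the even rows. They are dense in the support of $G^+$, so the state of an odd row is determined by its inner products with them. Round the first $J$ of these down to multiples of $2^{-J}$. For an odd row $\ell$ and a column $i$, take the empirical law of the spins in column $i$ over all odd rows with the same rounded values as $\ell$. By the law of large numbers and martingale convergence, as $J\to\infty$ this tends to the survey from which $\sigma^\ell_i$ was drawn.

Hence the array of surveys in the odd rows also has exchangeable columns. The joint profile of two rows is a symmetric function of the columns, so swapping columns $0$ and $1$ proves~\eqref{eq:inv}.

Whenever $W>0$ we have $\hat a\ge1/(1+z^{-D})$. Also $\E[w\mid\pi]\ge\Pr[D=0]>0$. So~\eqref{eq:inv} shows that $a>0$ almost everywhere. Then $W>0$ and $\hat b>0$, and a second use of~\eqref{eq:inv} gives $b>0$.

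For the last part, let $\mathcal P$ be the set of states whose profile gives $\mathcal E$ probability more than $\delta$. Since $W>0$, we have $G^+(\mathcal P)>0$ exactly when $G(\mathcal P)>0$. The quantity $\one\{P_1\in\mathcal P\}/G^+(\mathcal P)$, read as $0$ if $G^+(\mathcal P)=0$, is also a symmetric function of the columns. Multiply it by the indicator that row $1$ has its survey in $\mathcal E$ in a given column, and take expectations. For column $0$, the hypothesis applied to $G$ conditioned on $\mathcal P$ gives at most $\delta\Pr[G(\mathcal P)>0]$. For column $1$ we get strictly more than this, unless $\Pr[G(\mathcal P)>0]=0$.
\end{proof}

The next three lemmas do not refer to the formula. They hold uniformly for $z\in[0,4]$, and remain true if $\tau$ is replaced by $\tau^{20}$. We first note a consequence of (A). A clause with at least $k-2d^3$ inputs has $S\ge z+\sum_ip_{1,i}$, and the right side has mean at least $2$. The standard lower tail bound for sums of independent nonnegative variables gives
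\begin{equation}\label{eq:lower}
\Pr[S\le1]\le\exp(-1/2\tau^4)\,.
\end{equation}

\begin{lemma}\label{lem:tails}
Let $\avg\cdot$ be the average for any probability measure on states that satisfy (A) and have $0<b<\infty$. Let $\hat\pi$ be the law given by $\hat\pi(\mathcal E)=\E[\avg{W\one\{\hat p\in\mathcal E\}}/\avg W]$, and let $y_1\ge d^2$.
\begin{enumerate}
\item $\hat\pi$ satisfies $\mathrm U(d^2)$.
\item If the states satisfy $\mathrm U(y_1)$, then $\hat\pi$ satisfies $\mathrm L(y_1)$.
\item If the states satisfy $\mathrm U(y_1)$ and $\mathrm L(y_1)$, then $\hat\pi$ satisfies $\mathrm U(2y_1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call an input \emph{hard} for a state if $b>1$ in part 1, or if $b>\e^{y_1}$ in parts 2 and 3. Let $h_i$ indicate that input $i$ is hard. Every state has $k\,\E h_i\le\gamma$, where $\gamma=20\tau^4$ in part 1 and $\gamma=k\e^{-d^2-100y_1}$ otherwise. For part 1 this is because $b>1$ forces $p_1>1/4$ or $p_*>1/4$. Put $\tilde a_i=1$ if input $i$ is hard and $\tilde a_i=a_i$ if not. Since $f\le2p_1$ when $b\le1$, our hypotheses give $\E\tilde a_i^{-5}\le1+C/k$.

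We begin with part 2. For $d^2\le y\le y_1$, each state has
\[
\Pr[B<\e^{-y}]\le d\gamma+\e^{Cd-5y}\le\e^{-4y}\,.
\]
By Markov's inequality, $\avg W\ge\avg B\ge\e^{-y}/2$ except with probability $2\e^{-4y}$. If $\hat b<\e^{-2y}$, then $5^D>\e^y$ or $B<\e^{-y}$. Since $W\le5^D$,
\[
\hat\pi(b<\e^{-2y})\le2\e^{-4y}+2\e^y\big(\E[5^D;5^D>\e^y]+\e^y\e^{-4y}\big)\le\e^{-y}\,.
\]

For parts 1 and 3, fix $y\ge0$ and condition on $D$ and the clause sizes. For a set $I$ of inputs, let $\avg\cdot_I$ be the average reweighted by $\prod_{i\in I}a_i$. When $\hat b>1$ we have $W\le2B$. Hence $\hat\pi(b>\e^y)\le2\,\E R$, where
\[
R=\frac{\avg{B\,\one\{\hat b>\e^y\}}}{\avg B}\le1\,.
\]
The denominator can be arbitrarily small. The idea is that only a few inputs are responsible for this, and we can reweight by those first.

Let $\mathcal E_I$ be the event that $\prod_jX_j>\e^y$ after the inputs in $I$ have been deleted. It contains the event $\hat b>\e^y$. If $\sum_{i\notin I}\avg{h_i}_I\le1/2$, then with $\avg\cdot_I$-probability at least $1/2$ no input outside $I$ is hard. By Cauchy--Schwarz, $\avg{\prod_{i\notin I}a_i}_I\avg{\prod_{i\notin I}\tilde a_i^{-1}}_I\ge1/4$ in that case, and so
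\[
R\le R_I:=4\,\avg{\one_{\mathcal E_I}}_I\,\Big\langle\prod_{i\notin I}\tilde a_i^{-1}\Big\rangle_{\!I}\,.
\]
Whether or not that sum is at most $1/2$, we therefore have
\[
R\le R_I+\sum_{i\notin I}2\avg{h_i}_I\,R\,.
\]
Start with $I=\emptyset$, and in the $i$th term apply the same inequality with $I\cup\{i\}$. Do this to depth $r$, and then use $R\le1$.

Suppose that every state has $\Pr[\mathcal E_I]\le\delta_D$ whenever $|I|<r$. The inputs outside $I$ are independent of $\avg\cdot_I$. So given the inputs in $I$, the sum $\sum_{i\notin I}2\avg{h_i}_I$ has expectation at most $2D\gamma$, and by Cauchy--Schwarz $R_I$ has expectation at most $4\e^{CD}\sqrt{\delta_D}$. Taking expectations in our expansion, starting from the last input chosen, gives
\begin{equation}\label{eq:compress}
\E[R\mid D]\le8\,\e^{CD}\sqrt{\delta_D}+(4D\gamma)^r\,.
\end{equation}
Here we summed a geometric series if $4D\gamma\le1$; otherwise the bound is trivial.

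For part 1, take $y=0$ and $r=\lceil d^3\rceil$. By~\eqref{eq:lower} we can take $\delta_D=D\exp(-1/2\tau^4)$. Since $\E D^r\le(d+r)^r$, we get $\hat\pi(b>1)\le\e^{-d^3}$, which implies $\mathrm U(d^2)$.

For part 3, take $d^2\le y\le2y_1$ and $r=3$. A clause with at least $k-4$ inputs has $\Pr[X>\e^{2y'}]\le\e^{-(k-4)y'}$ for $d^2\le y'\le y_1$. Together with~\eqref{eq:lower}, this shows that $X$, truncated to the interval $[1,\e^{2y_1}]$, has 600th moment at most $2$. So we can take $\delta_D=2^D\e^{-600y}$, and~\eqref{eq:compress} gives
\[
\hat\pi(b>\e^y)\le\e^{Cd-300y}+Cd^3\gamma^3\le\e^{-d^2-100y}\,.\qedhere
\]
\end{proof}

By Lemma~\ref{lem:tails}, part 3 of Lemma~\ref{lem:inv}, and induction on $y_1=d^2,2d^2,4d^2,\ldots$, \emph{almost every state is tame}. In a tame state, all clauses look nearly alike.

\begin{lemma}\label{lem:clause}
For a tame state,
\begin{equation}\label{eq:fmoments}
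k\,\E f=k\,\E p_1+O(\tau^4)\,,\qquad k\,\E f^2=O(\tau^4)\,,\qquad k\,\E c=O(\tau^4)\,.
\end{equation}
For a clause with between $k-3$ and $k$ inputs, $S$, $X$ and $1/t$ have bounded $L^{32}$ norms. With $t_0=\e^{-s}/x$, the variables $X-x$, $Y$, $t/t_0-1$ and $t_0/t-1$ are negligible in $L^{16}$.
\end{lemma}

\begin{proof}
When $b\le1$ we have $a\ge1/2$ and $f-p_1=p_1^2/a$. The event $b>1$ contributes $O(\e^{-d^2})$ to any moment of $f$ of order up to $64$. This gives~\eqref{eq:fmoments}, and also $\E\prod_i(1+f_i)^{64}\le C$. By~\eqref{eq:lower} and the lower tail of $b$, we have $\E X^{64}\le C$. The $L^{32}$ bounds follow, since $S\le5\prod_i(1+f_i)$ and $1/t=X\prod_i(1+f_i)$. By~\eqref{eq:fmoments}, with probability $1-O(\tau)$ we have $|\sum_if_i-s|\le\sqrt\tau$, $\sum_if_i^2\le\tau$ and $\sum_ic_i\le\tau$. On this event the four variables are $O(\sqrt\tau)$, and Cauchy--Schwarz takes care of its complement.
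\end{proof}

We now compare two tame states. Define
\[
\mu=k\,\E(f-f')\,,\qquad\nu=k\,\E|c-c'|\,,\qquad\Lambda^2=\mu^2+\nu^2+k\,\E(f-f')^2+k\,\E(c-c')^2\,.
\]
The survey map shrinks every part of $\Lambda$ except $\mu$. It may enlarge $\mu$, but it reverses its sign.

\begin{lemma}\label{lem:contract}
Let $P,P'$ be tame states. Let $w=1$, or let $w=WW'/\avg W^2$ where $\avg\cdot$ averages over any measure on tame states. Then, averaging over the gadget, $\E w=1+\iota$ and
\begin{gather}
k\,\E\big[w(\hat f-\hat f')^2+w(\hat c-\hat c')^2\big]\le\iota\Lambda^2\,,\qquad k\,\E\big[w\,|\hat c-\hat c'|\big]\le\iota\Lambda\,,\label{eq:con1}\\
k\,\E\big[w(\hat f-\hat f')\big]=-\lambda\mu+O(d\nu)+\iota\Lambda\,,\label{eq:con2}
\end{gather}
where $\lambda\ge0$ depends only on the two profiles.
\end{lemma}

\begin{proof}
We treat the second choice of $w$. For $w=1$, drop the weights. By~\eqref{eq:new} and Jensen's inequality,
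\[
w\le4\prod_{j=1}^Dw_j\,,\qquad\text{where}\quad w_j=\max(1,X_j)\max(1,X_j')\,t_jt_j'\,\avg{t_j^{-2}}\,.
\]
The $w_j$ are independent. Lemma~\ref{lem:clause} gives $\E[w_j\max(X_j,X_j')^2]=x^2+\iota$ and $\E[w_j\max(Y_j,Y_j')]=\iota$. We claim also that
\begin{equation}\label{eq:oneclause}
\E\big[w_j(X_j-X_j')^2+w_j(Y_j-Y_j')^2\big]\le C\Lambda^2\,.
\end{equation}

Let $\Delta=|\sum_i(f_i-f_i')|+\sum_i|c_i-c_i'|$, summed over the inputs of clause $j$. Then $|S-S'|\le\Delta$, and both $|X-X'|$ and $|Y-Y'|$ are at most $(1+X)(1+X')\Delta$. So we must bound $\E[\xi\Delta^2]$, where $\xi=w_j(1+X)^2(1+X')^2$. Let $X^{-i}$ be the value of $X$ with input $i$ deleted. Then $X\le X^{-i}$. Moreover $a_iS\ge p_{1,i}+a_i/X^{-i}\ge\min(1,1/X^{-i})$, so
\[
1/t\le(1+X^{-i})\prod_{l\ne i}(1+f_l)\,.
\]
Hence for each $i$ we have $\xi\le\xi_i$, where $\xi_i$ does not depend on input $i$ and $\E\xi_i^2\le C$.

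Let $\delta_i$ stand for either $f_i-f_i'$ or $|c_i-c_i'|$. Then $k|\E\delta_i|\le\Lambda$ and $k\,\E\delta_i^2\le\Lambda^2$. The sum of the terms with $|\delta_i|\le\Lambda$ has $L^4$ norm $O(\Lambda)$, so by Cauchy--Schwarz it contributes $O(\Lambda^2)$. The square of the sum of the other terms is at most $\sum_i\delta_i^2(1+N_i)$, where $N_i$ counts the $l\ne i$ with $|\delta_l|>\Lambda$. Since $\E N_i^2\le2$, these terms contribute at most $\sum_i\E\delta_i^2\,\E[\xi_i(1+N_i)]=O(\Lambda^2)$. This proves~\eqref{eq:oneclause}.

Now change the factors of $\hat b$ and $\hat c$ one at a time. Since $Y\le X$, we get
\begin{align*}
\E\big[w(\hat b-\hat b')^2+w(\hat c-\hat c')^2\mid D\big]&\le CD^2\Lambda^2(x^2+\iota)^{D-1}\,,\\
\E\big[w\,|\hat c-\hat c'|\mid D\big]&\le CD\Lambda\,\iota^{D-1}\,.
\end{align*}
Averaging over $D$ and using~\eqref{eq:small} gives~\eqref{eq:con1}.

If $1\le D\le d^2$, then by Lemma~\ref{lem:clause} the ratio $W/(t_0^D(1+x^D))$ and its reciprocal are within $\iota$ of $1$ in $L^8$, for every tame state. By Jensen's inequality the same holds for $\avg W$, so $\|w-1\|_2=\iota$. If $D=0$ then $w=1$, and in all cases $\|w\|_2\le C^D$. The event $D>d^2$ has probability at most $\e^{-d^2}$. Hence $\E w=1+\iota$. Given $D$ we also have $\|\hat b-\hat b'\|_2\le CD\Lambda(x+\iota)^{D-1}$, and $k\,\E[D(x+\iota)^{D-1}]=O(d)$. It follows that
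\[
k\,\E\big[|w-1|\,|\hat b-\hat b'|\big]\le\iota\Lambda\,.
\]
Without the weight, the mean value theorem gives
\[
k\,\E(\hat b-\hat b')=k\e^{-d}\big(\e^{d\,\E X}-\e^{d\,\E X'}\big)=d\tilde s\,\E(X-X')
\]
for some $0\le\tilde s\le6$. Finally, $\E\Delta^2=O(\Lambda^2)$, so
\[
\E(X-X')=-\E[XX'(S-S')]=-x^2\mu+O(\nu)+\iota\Lambda\,.
\]
Together with the second bound in~\eqref{eq:con1}, this proves~\eqref{eq:con2} with $\lambda=d\tilde sx^2$.
\end{proof}

Suppose a joint profile of tame states satisfies~\eqref{eq:inv}. Then~\eqref{eq:con1} bounds $\nu$ and the last two terms of $\Lambda^2$, and~\eqref{eq:con2} gives $(1+\iota+\lambda)|\mu|\le\iota\Lambda$. So $\Lambda\le\iota\Lambda$, and
\begin{equation}\label{eq:zero}
\Lambda=0\,.
\end{equation}
Thus at a good point, $G$ is almost surely concentrated on a single state. Then $w=1$, and~\eqref{eq:inv} says that the profile of this state is a tame fixed point of the survey map.

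\section{Counting the clusters}\label{sec:count}

Write $S^{(r)}$ and $t^{(r)}$ for the values of $S$ and $t$ in a clause with $r$ inputs.

\begin{lemma}\label{lem:fixed}
For all $z\in[0,4]$ and $\eta\in[0,1]$, the survey map has a unique tame fixed point. Evaluated there, the function
\[
\Sigma(d,z,\eta)=\E\ln(1+f)+d\,\E\Big[\ln S^{(K-1)}-\frac{K-1}{K}\ln S^{(K)}\Big]
\]
is continuous, and $(k/d)\,\Sigma=\Phi+O(\tau^{20})$.
\end{lemma}

\begin{proof}
Given two tame fixed points, apply the survey map to a coupling of them, using the same gadget for both. This is a continuous map from the compact convex set of couplings to itself. By Schauder's theorem some coupling is fixed. It satisfies~\eqref{eq:inv} with $w=1$, so by~\eqref{eq:zero} the two fixed points are equal.

For existence, put $\kappa=\tau^{20}$, and let $\mathcal K$ be the set of laws that are tame with $\kappa$ in place of $\tau$. This set is compact and convex. It is nonempty, since it contains the point mass with $p_1=s/k$ and $p_*=0$. Take $\pi\in\mathcal K$ with $k\,\E p_1=s+\delta$, and let $\hat\pi$ be its image. By Lemma~\ref{lem:tails} for a single state, $\hat\pi$ satisfies the tail conditions. By Lemma~\ref{lem:clause} and~\eqref{eq:small}, both $k\,\E\hat b^2=k\e^{-d(1-\E X^2)}$ and $k\,\E\hat c=k\e^{-d(1-\E Y)}$ are $\e^{-\Omega(d)}$. So $\hat\pi$ satisfies the last two conditions of (A).

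By~\eqref{eq:fmoments} we have $\|S-(z+s+\delta)\|_2=O(\kappa^2)$, so $\E X=x-x^2\delta+O(\kappa^2)$. Since $|\hat p_1-\hat b|\le\hat c+\hat b^2$,
\[
k\,\E\hat p_1=k\e^{-d(1-\E X)}+\e^{-\Omega(d)}=s-dsx^2\delta+O(d^2\kappa^2)\,.
\]
The mixture $(1-d^{-2})\pi+d^{-2}\hat\pi$ therefore has $|k\,\E p_1-s|\le(1-d^{-2})\kappa+O(\kappa^2)\le\kappa$, and lies in $\mathcal K$. Schauder's theorem gives a fixed point of this damped map, and hence of the survey map.

Any limit of tame fixed points, as the parameters converge, is again a tame fixed point. By uniqueness, the fixed point depends continuously on the parameters. The tail conditions make the logarithms uniformly integrable, so $\Sigma$ is continuous. Finally,
\[
\frac kd\,\Sigma=\frac kd\,\E\ln(1+f)+\E\Big[\frac kK\ln S^{(K)}\Big]-k\,\E\ln\frac{S^{(K)}}{S^{(K-1)}}\,.
\]
The last ratio is $1+X(f+c(1-Q))$, where $f$ and $c$ belong to the extra input. By~\eqref{eq:fmoments} and Lemma~\ref{lem:clause}, the three terms are $s/d$, $-\ln x$ and $-sx$, up to $O(\kappa)$.
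\end{proof}

The function in~\eqref{eq:sigma} is $\Sigma(d)=\Sigma(d,0,0)$. For $z=0$ we have $\Phi=1/(dx)-\ln x-1$ and $x=x_0+O(1/d)$. Since $\ln3>1>\ln(8/3)$, it follows that $\Sigma(d_-)>0>\Sigma(d_+)$. At a root of $\Sigma$ we get $x=1/\e+1/d+O(1/d^2)$. Substituting this in $\ln k=d(1-x)-\ln x$ gives $\ln k=d(1-1/\e)+O(1/d)$, which is the estimate of $\dstar$ in Theorem~\ref{thm:main}.

\begin{lemma}\label{lem:count}
Let $d_-\le d<\dstar$. For all sufficiently small $\eta\ge0$ and $z>0$, we have $n^{-1}\ln Z\to\Sigma(d,z,\eta)>0$ in probability. The bound on $\eta$ does not depend on $z$.
\end{lemma}

\begin{proof}
We first show that $n^{-1}\E\ln Z\to\Sigma$ at every good point. Let $F$ and $F^+$ be as in Section~\ref{sec:cavity}. We obtain $F_n(d,\eta)$ from $F$ by adding a Poisson number of clauses of each size $r$, with mean $d\Pr[K=r](r-1)/r+o(1)$. Every subsequential limit $G$ is a single state, whose profile is the fixed point of Lemma~\ref{lem:fixed}. The changes in $\ln Z$ are uniformly integrable by~\eqref{eq:lip}, so
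\[
\E\ln Z\big(F_{n+1}(d,\eta)\big)-\E\ln Z\big(F_n(d,\eta)\big)\to\E\ln W-d\,\E\Big[\frac{K-1}{K}\ln t^{(K)}\Big]\,.
\]
By~\eqref{eq:new} the terms $\E\ln a$ cancel, leaving $\Sigma$. Now average over $n$.

Next, follow the path of straight segments
\[
(d_-,4,0)\to(d_-,z,0)\to(d,z,0)\to(d,z,\eta)\,.
\]
Since $\Sigma(\cdot)>0$ on $[d_-,d]$, continuity gives $\Sigma>2z$ on the last two segments when $z$ and $\eta$ are small. We also take $z<\eps$. The first point is good, since there $Z\ge4^m$ and $\Phi=\ln4+O(\e^{-d/12})$.

By equicontinuity, the good points form an open subset of the path, and the points where $n^{-1}\E\ln Z\to\Sigma$ form a closed subset. We have just shown that the first set is contained in the second. The second is contained in the first, since $(k/d)\Sigma=\Phi+O(\tau^{20})$ and $k>d$. So both are the whole path.
\end{proof}

This gives one half of Theorem~\ref{thm:main}.

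\begin{theorem}\label{thm:unsat}
If $d'>\dstar$ then $F_n(d',0)$ is unsatisfiable w.h.p.
\end{theorem}

\begin{proof}
Given $\delta>0$, choose $d<\dstar$ and a small $z$ with $\Sigma(d,z,0)<\delta$. Each cluster of solutions has weight $1$, so w.h.p.\ $F_n(d,0)$ has at most $\e^{\delta n}$ of them. In each one, at least half the variables have spin $0$. A new random clause therefore destroys it with probability at least $2^{-k}$. After $2^{k+1}\delta n$ new clauses, w.h.p.\ no solution is left. Now take $\delta$ small.
\end{proof}

\section{Covering the last few clauses}\label{sec:boost}

Fix $d\in[d_-,\dstar)$ and a small $\eta>0$. From now on constants may depend on $k$. By Lemma~\ref{lem:count}, for every small $z$ we have $Z\ge1$ w.h.p., so some packing has $2^nz^u\ge1$. Letting $z$ tend to zero, we find that w.h.p.\ $F_n(d,\eta)$ has a packing with $u=o(n)$. We will show that this forces the \emph{long} clauses, those of size $k$, to be exactly satisfiable. First we move all the defects away from the short clauses.

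\begin{lemma}\label{lem:repair}
W.h.p.\ $F_n(d,\eta)$ has a packing that covers every short clause, and all but $o(n)$ long ones.
\end{lemma}

\begin{proof}
Let $H$ be the bipartite graph of variables and clauses, restricted to the variables that occur in short clauses. Explore $H$ from a short clause, passing to other short clauses either directly or through one long clause. This is dominated by a branching process with mean at most $2\eta dk(1+dk)$, which is subcritical for small $\eta$. By the standard facts about subcritical random graphs, the component sizes have exponential tails, and w.h.p.\ no component has more than one cycle.

Each component then has a packing that covers its short clauses. To find one, set the variables on the cycle to false, or any one variable if there is no cycle, and work outward. Each short clause still has an unset variable when we reach it, since $k-1\ge3$. We make one such variable true if the clause is not yet covered, and make all other new variables false.

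Now take a packing with $u=o(n)$. For each component containing an uncovered short clause, remove the variables of that component and all variables sharing a clause with them. Then insert the packing we found for it. This does not affect the other components of $H$. Any $o(n)$ components contain $o(n)$ variables, and any $o(n)$ variables have total degree $o(n)$. So only $o(n)$ long clauses become uncovered.
\end{proof}

Condition on the number $m$ of long clauses, and let $M=\lfloor\eta\mb/2\rfloor$. Let $A_1,A_2,\ldots$ be independent random short clauses. Define $\theta_r$ as the largest $j\le M$ for which there is a set of variables that satisfies $A_1,\ldots,A_j$ exactly, and is a packing of the long clauses with at most $r$ of them uncovered. Put $\theta_r=-1$ if there is no such $j\ge0$. By Lemma~\ref{lem:repair}, $\theta_r=M$ w.h.p.\ for some $r=o(n)$. Our goal is to show that $\theta_0\ge0$ w.h.p.

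For a long clause $A$, define $\theta^A_r$ in the same way, except that $A$ may be left uncovered without counting toward $r$.

\begin{lemma}\label{lem:shift}
Let $\beta=k/(k-1/2)>1$. For all $r\ge0$ and integers $y\ge1$, we have $\Pr[\theta^A_r-\theta_r>y]\le Cy^{-\beta}$.
\end{lemma}

\begin{proof}
Let $\mathcal T_j$ be the family of packings of the long clauses other than $A$ that leave at most $r$ of them uncovered and satisfy $A_1,\ldots,A_j$. These families decrease with $j$, and are independent of $A$. Let $j_0$ be the first $j$ at which no member of $\mathcal T_j$ satisfies $A$. If $j_0>M$ then $\theta_r=\theta_r^A=M$, so suppose $j_0\le M$. Let $\mathcal T$ consist of the members of $\mathcal T_{j_0}$ that are disjoint from $A$. If $\theta^A_r-\theta_r>y$, then some member of $\mathcal T$ satisfies the next $y$ short clauses.

For a set $J$ of variables, let $\mathrm{cl}_j(J)$ be the set of variables that lie in no member of $\mathcal T_j$ disjoint from $J$. This set increases with both $j$ and $J$. If no member of $\mathcal T_j$ satisfies $A$, then each variable of $A$ lies in $\mathrm{cl}_j$ of the other $k-1$.

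Put $N=\lceil y^{1/(k-1/2)}\rceil$. Add independent uniform variables to $A$ to form $k$ lists $J_1,\ldots,J_k$ of length $N$, where $J_i$ begins with the $i$th variable of $A$. Let $J$ be their union. Call $\mathcal T$ \emph{robust} if $|\mathrm{cl}_{j_0}(J)|\le n/N$ with probability at least $1/2$ over the added variables.

We first show that $\mathcal T$ is rarely robust. Let $V_i$ be the largest of the nested sets $\mathrm{cl}_j(\bigcup_{l\ne i}J_l)$, $j\le M$, that has size at most $n/N$. Take $V_i=\emptyset$ if there is none. Then $V_i$ is independent of $J_i$, so the number $D_i$ of entries of $J_i$ in $V_i$ is dominated by a binomial of mean $1$. If $|\mathrm{cl}_{j_0}(J)|\le n/N$, then for every $i$ the first entry of $J_i$ lies in $V_i$. By symmetry and H\"older's inequality, this has probability
\[
N^{-k}\,\E\prod_{i=1}^kD_i\le CN^{-k}\,.
\]
So $\mathcal T$ is robust with probability at most $2CN^{-k}=O(y^{-\beta})$.

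Now suppose $\mathcal T$ is not robust. Require $k(N-1)$ random variables to be false, and then impose $N^{k-1}$ random short clauses. With probability at least $1/2$, the first step leaves more than $n/N$ variables false in every remaining member. In that case the second step empties the family with probability at least $1-1/\e$. The overall probability of emptying $\mathcal T$ is at least $0.31$.

We can replace each requirement that a variable be false by $L$ short clauses, losing at most $2/L$ in this probability. To see this, condition on all the other constraints, and let $\rho$ be the fraction of variables that are true in every remaining member. The requirement empties the family with probability $\rho$. A short clause does so with probability at least $\rho^2$, and $(1-\rho^2)^L\le1-\rho$ when $\rho\ge2/L$. Taking $L=100kN$, we conclude that $N^{k-1}+100k^2N^2\le CN^{k-1}$ short clauses empty $\mathcal T$ with probability at least $1/4$.

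Since $j_0$ is a stopping time, the clauses after it are independent of $\mathcal T$. So a family that is not robust survives $y$ of them with probability at most $(3/4)^{\lfloor y/CN^{k-1}\rfloor}$. This is smaller than any power of $y$ as $y$ grows.
\end{proof}

\begin{theorem}\label{thm:sat}
If $d'<\dstar$ then $F_n(d',0)$ is satisfiable w.h.p.
\end{theorem}

\begin{proof}
Choose $d$ and $\eta$ above so that $(1-\eta)d>d'$. If $\theta_{r+1}>\theta_r$, then a packing that attains $\theta_{r+1}$ leaves exactly $r+1$ long clauses uncovered. Each such clause $A$ has $\theta_r^A\ge\theta_{r+1}$. Summing Lemma~\ref{lem:shift} over the $m$ long clauses therefore gives
\[
\Pr[\theta_{r+1}-\theta_r>y]\le\frac{Cm}{r+1}\,y^{-\beta}\,.
\]
Since $\beta>1$, it follows that $\E[\theta_{r+1}-\theta_r]\le C(m/(r+1))^{1/\beta}$ for $r<m$. Hence
\[
\E[\theta_r-\theta_0]\le Cm^{1/\beta}\,r^{1-1/\beta}\,.
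\]
For $r=o(n)$ this is $o(n)$, while $\theta_r=M=\Theta(n)$ w.h.p. So $\theta_0\ge0$ w.h.p., which says that the long clauses have an exact cover. They form a copy of $F_n((1-\eta)d,0)$, and the theorem follows by monotonicity.
\end{proof}

Lemma~\ref{lem:fixed} and Theorems~\ref{thm:unsat} and~\ref{thm:sat} together prove Theorem~\ref{thm:main}.

\end{document}
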